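\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{fancybox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{algbox}%
 {\noindent\begin{Sbox}\begin{minipage}{6.2in}}%
 {\end{minipage}\end{Sbox}\fbox{\TheSbox}}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}

\title{Deterministic Approximate Undirected Maximum Flows in\\
$O(m\epsilon^{-1}\polylog(n))$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes $(1+\epsilon)$-approximate maximum
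flows and minimum cuts in undirected graphs with arbitrary capacities in
$O(m\epsilon^{-1}\polylog(n))$ time. Earlier algorithms with polylogarithmic
overhead for this problem are randomized, and the best published deterministic
bound was $m^{1+o(1)}$, even for constant $\epsilon$. Our algorithm never
constructs a congestion-approximator. It works with a family of cuts that may be a
poor approximator, verifies only the demands that actually arise, and makes a local
repair by a recursive flow computation whenever a verification fails.
\end{abstract}

\section{Introduction}

The maximum flow problem asks how much flow can be sent between two vertices within
given edge capacities. In undirected graphs, approximate solutions can be found
quickly by iterative numerical methods~\cite{CKMST11,LRS13}. Sherman~\cite{She13}
and Kelner \textit{et al.}~\cite{KLOS14} reached almost-linear time in this way.
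Sherman's method is driven by a congestion-approximator, a small family of cuts that
estimates the congestion needed by every demand. R\"acke, Shah and
T\"aubig~\cite{RST14} showed how to build such a family from approximate maximum
flows. Peng~\cite{Pen16} combined the two reductions recursively and obtained a
randomized algorithm with running time
$O(m\log^{32}n\log^2\log n\cdot\max\{\log^9n,\epsilon^{-3}\})$.

This bound has since been improved in several ways. Sherman~\cite{She17} reduced the
dependence on the error to $\epsilon^{-1}$. Li, Rao and Wang~\cite{LRW25} built the
approximator from the bottom up, and Fleischmann, Li and Li~\cite{FLL25} and
Vaughn~\cite{Vau26} removed most of the logarithmic factors. Following the
almost-linear time exact algorithm of Chen \textit{et al.}~\cite{CKL22},
Wice~\cite{Wic26} recently used congestion-approximators to compute exact maximum
flows in $O(m\polylog(n))$ expected time for polynomially bounded integer capacities.

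All of these near-linear time algorithms are randomized. The fastest deterministic
algorithms, approximate~\cite{CGL20} or exact~\cite{BCP23}, take $m^{1+o(1)}$ time
(see also the discussion in~\cite{PY26}). The difficulty is that building an
approximator involves certifying that clusters are expanders. In near-linear time
and with polylogarithmic loss, this is done with random projections, as in the
cut-matching game~\cite{KRV09}.

In this paper we remove the randomness. We compute $(1+\epsilon)$-approximate
maximum flows and minimum cuts deterministically in $O(m\epsilon^{-1}\polylog(n))$
time (Theorem~\ref{thm:main} and Corollary~\ref{cor:st}). The key observation is
that expansion never needs to be certified. It suffices to route the residual
demands produced by the iterative method, provided that each failure is repaired at
a cost proportional to the part of the graph that caused it. The algorithm repeats
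the following steps.
\begin{enumerate}
\item Adjust the flow until the residual demand is small on every cluster of a
tentative hierarchy.
\item Try to route the residual demand over a sparse set of \emph{links}, which are
virtual edges known to embed in the graph. This routing is updated dynamically as
the residual changes.
\item If the routing gets stuck in some set, solve a local flow problem out of that
set by the same method, using only lower levels of the hierarchy. This either
produces new links or splits a cluster.
\end{enumerate}
New links always cross a cut that had few links, which bounds the total size of the
local problems by $m\polylog(n)$. Their running times therefore add over the levels
instead of multiplying. Links are embedded almost entirely on edges of the graph
itself, so their congestion does not multiply either.

Several ingredients come from earlier work. The hierarchy is modeled on expander
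hierarchies~\cite{GRST21}, and the use of lower levels to solve the flow problems of
a higher level is from~\cite{LRW25}. The first step is a form of cut
toggling~\cite{HJPW23}, and its use on local problems is related to~\cite{LS25}.
Adding a matching across a sparse cut of the earlier matchings is the strategy of
Khandekar, Khot, Orecchia and Vishnoi~\cite{KKOV07}. The invariant in the second
step is that of dynamic edge orientations~\cite{KKPS14}. Our outer loop is
Rockafellar's proximal method of multipliers~\cite{Roc76}, with weight increases in
the spirit of~\cite{CKMST11,Mad13}.

Section~\ref{sec:background} lists the standard tools that we use.
Section~\ref{sec:structure} describes the hierarchy and the routing,
Section~\ref{sec:algo} the repairs, and Section~\ref{sec:flow} the outer loop.
The result has the following limitations.
\begin{enumerate}
\item The exponent of $\log n$ is far larger than in the randomized algorithms. We
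have not tried to optimize it.
\item We do not reach a polylogarithmic dependence on $1/\epsilon$, and so we do not
derandomize the exact algorithm of~\cite{Wic26}.
\item The final family of cuts need not be a good approximator for other demands.
In particular, we do not obtain a deterministic expander decomposition.
\end{enumerate}

\section{Background}
\label{sec:background}

Let $G=(V,E)$ be connected, with integer capacities $u_e\in[1,U]$ and an arbitrary
orientation of its edges. Running times count arithmetic operations, comparisons and
floors. We describe a flow $f$ by its normalized values $x_e=f_e/u_e$, so its
congestion is $\norm{x}_\infty$. Its vector of net outflows is $Bx$. A demand is a
vector $b$ with sum zero, and $\opt(b)=\min\{\norm{x}_\infty:Bx=b\}$.

The \emph{ratio} of a cut $S$ is $b(S)/u(S)$, where $u(S)$ is the capacity of the
edges leaving $S$. The maximum ratio equals $\opt(b)$. As in~\cite{Pen16}, a
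\emph{$(1+\epsilon)$-approximate flow/cut solution} is a flow meeting $b$ together
with a cut, such that the congestion is at most $1+\epsilon$ times the ratio.

For potentials $y\in\mathbb R^V$ and an edge $e=(v,v')$, put
$(\nabla y)_e=u_e(y_v-y_{v'})$. Then $\ip{y}{Bx}=\ip{\nabla y}{x}$, and hence
\begin{equation}\label{eq:dual}
|\ip{y}{b}|\le\opt(b)\norm{\nabla y}_1 .
\end{equation}
If $\ip{y}{b}>\norm{\nabla y}_1$, then integrating over thresholds shows that some
level set $\{v:y_v\ge\vartheta\}$ has ratio greater than $1$. It can be found by
sorting. We write $\clip(z)$ for the point of $[-1,1]$ nearest to $z$.

\subsection{Spanning Trees and Rounding}

An edge of a maximum capacity spanning tree is a heaviest edge of the cut that it
defines. This gives a crude approximation, also used in~\cite{She13}.

\begin{lemma}\label{lem:tree}
If routing $b$ on a maximum capacity spanning tree has congestion $\omega$, then the
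most congested tree edge defines a cut of ratio at least $\omega/m$.
\end{lemma}

\begin{lemma}[from \cite{ST83,KP15}]\label{lem:round}
Let $f$ be a flow on $k$ edges with net outflow $F$ at $s$. Suppose that the absolute
net outflows at nodes other than $s,t$ sum to at most $F'<F$. In deterministic time
$O(k\log k)$ we can find an integral acyclic $s$--$t$ flow $f'$ of value at least
$F-F'$ with $|f'_e|\le\lceil|f_e|\rceil$ for all $e$.
\end{lemma}

To obtain this statement, first cancel cycles with dynamic trees~\cite{ST83}. A pass
in topological order removes excess outflow at nodes other than $s$, and a reverse
pass removes excess inflow at nodes other than $t$. Finally, flow
rounding~\cite{KP15} rounds each edge up or down without decreasing the value.

\subsection{Degree Reduction and Parameters}

Replace each vertex $v$ by a path with one copy of $v$ for each incident edge. Give
the path edges capacity $u(\{v\})$, and place $b_v$ on one copy. Flows transfer in
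both directions without increasing congestion. A cut transfers back without
decreasing its ratio, by putting $v$ on the side of the copy that holds $b_v$. We may
therefore assume that $G$ has maximum degree $3$, and we reuse $n$ and $U$ for the
new graph.

Let $\ell=\lceil\log_2(4nU)\rceil$, $W=2n$ and $d=4\ell+3$. The notation $\Ot$ hides
powers of $\ell$. For a large absolute constant $c$, we choose the left-hand sides
below, in order, as the smallest powers of two with
\begin{gather*}
\Lambda\ge c\ell^2,\qquad 1/\beta\ge c\ell^5,\qquad 1/\phi\ge1728d^2/\beta,\qquad
M\ge4\ell/\phi,\qquad \kappa\ge(\ell+1)M/\phi,\\
1/\gamma\ge c\ell^{10}/\beta^2,\qquad K\ge12\ell^2/\gamma,\qquad
1/\eta\ge24\kappa K^2/\beta .
\end{gather*}
All of them are $\Ot(1)$. We also put $Q=\ell/\gamma$.

\section{A Tentative Congestion-Approximator}
\label{sec:structure}

Every vertex has a weight $w_v$, which starts at $1$ and changes only by doubling.
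We think of $v$ as having $w_v$ numbered \emph{slots}. The weight of an edge
$e=(v,v')$ is $w_e=\min\{w_v,w_{v'}\}$. Our estimates assume that $w(V)\le W$, and
Lemma~\ref{lem:total} shows that this remains true.

To limit how often a vertex is used, the algorithm \emph{touches} it. A vertex that
has been touched $1/\gamma$ times at its current weight doubles its weight. Thus each
vertex is touched at most $Q$ times, and touches add at most $\gamma$ times the total
weight touched.

\subsection{Clusters}

Let $\tau_i=U/K^i$, and let $L\le\ell$ be the first index with $\tau_L<1/W$. Let $G_i$
consist of the edges of capacity at least $\tau_i$. For each \emph{level}
$i=0,\dots,L$ we keep a partition of $V$ into \emph{clusters}, which refines the
partition of the next level. Level $0$ consists of singletons. For $i\ge1$, level $i$
starts as the components of $G_i$. We maintain
\begin{equation}\label{eq:cutedge}
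u_e\le\Lambda\tau_iw_e\qquad\text{for every edge $e$ between different clusters of
level $i$.}
\end{equation}

Clusters change only through $\textsc{Split}(i,X)$. Here $X$ lies in a cluster $C$ of
level $i$, $w(X)\le w(C\setminus X)$, and the edges of $G_i$ between $X$ and
$C\setminus X$ have total capacity at most $\tau_iw(X)$. The operation has three
steps.
\begin{enumerate}
\item For each cluster $D$ of level $1\le k\le i$ that meets $X$, remove $D\cap X$
from $D$ and make each component of $G_k[D\cap X]$ a new cluster. What remains of
$D$ counts as the same cluster as before.
\item Touch the vertices of $X$.
\item For each edge $e$ of $G_i$ between $X$ and $C\setminus X$, double the weight of
each endpoint until it is at least $u_e/(\Lambda\tau_i)$.
\end{enumerate}
This preserves refinement. It also preserves~\eqref{eq:cutedge}, which is automatic
for edges outside $G_i$ and is weaker at lower levels.

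A cluster $C$ of level $i\ge1$ is connected in $G_i$ when it is born. At that time we
fix an Euler tour of a spanning tree of $G_i[C]$, list the vertices by first visit,
and build a balanced binary tree over the list. The vertex sets of its nodes are the
\emph{blocks} of $C$. The \emph{spine} of a block is the part of the tour between the
first visits to its first and last vertices. Disjoint blocks use disjoint parts of
the tour. Blocks and spines never change.

A vertex of a block is \emph{live} if it is still in $C$. The \emph{mass} $\mu(Z)$ of
a block $Z$ is the sum of the weights of its vertices, where a vertex that has left
$C$ counts with the weight it had on leaving. We maintain
\begin{equation}\label{eq:live}
w(Z\cap C)\ge\beta\mu(Z')\qquad\text{whenever $Z$ has a live vertex and $Z'$ is its
parent.}
\end{equation}
While some block $Z$ violates this, we \emph{refill} it by doubling the weights of all
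its live vertices. Let $\mu_C$ be the final mass of the root block of $C$.

\begin{lemma}\label{lem:clusters}
The sum of $w(X)$ over all splits is $O(\ell^2W)$, and the sum of $\mu_C$ over all
clusters ever born is $O(\ell^3W)$. Refills and the third step of \textsc{Split} add
at most $n/4$ to the total weight.
\end{lemma}

\begin{proof}
Consider $\sum_Cw(C)\log_2w(C)$ over the clusters of level $i$. Its initial value and
its increases from added weight sum to $O(\ell W)$. Refinement never increases it,
and $\textsc{Split}(i,X)$ decreases it by at least $w(X)$. Summing over levels gives
the first bound. A split creates clusters of total weight at most $\ell w(X)$, and
each unit of initial or added weight enters at most $\ell$ clusters. This gives the
second bound.

The third step of \textsc{Split} adds at most $4w(X)/\Lambda$, for a total of
$O(\ell^2W/\Lambda)$. A block is refilled at most $\ell$ times, because a vertex that
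is live at its last refill was doubled by all of them. Each refill adds at most
$\beta\mu(Z')$. The tree of blocks has depth at most $\ell$, so refills in $C$ add at
most $2\beta\ell^2\mu_C$. The total is $O(\beta\ell^5W)$, and the claim follows from
the choice of $\Lambda$ and $\beta$.
\end{proof}

\subsection{Pieces and Links}

For each \emph{order} $j=0,\dots,\ell$, we partition the slots of $C$ into
\emph{pieces} of two kinds. Each maximal block of mass at most $2^j$ that has a live
vertex gives a \emph{block piece}, consisting of the slots of its live vertices. Each
live vertex with $w_v>2^j$ gives $w_v/2^j$ \emph{groups} of $2^j$ consecutive slots.
The vertices of a piece are the live vertices that own its slots.

A block piece keeps its identity as its slots change. It is destroyed when its mass
exceeds $2^j$ or its last vertex leaves. A group is destroyed when its vertex leaves.
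Pieces of order $0$ are single slots, and there is one piece of order $\ell$. Each
piece of order $j<\ell$ lies in a piece of order $j+1$, its \emph{parent}.

\begin{lemma}\label{lem:pieces}
A piece has at most $\ell+1$ children. A piece of order $j$ has at most $2^j$ slots,
and at least $\beta2^j$ unless it is the only piece of its order in its cluster. At
most $1+3\ell\mu_C/2^j$ pieces of order $j$ ever exist in $C$.
\end{lemma}

\begin{proof}
Inside a block of mass at most $2^{j+1}$, the blocks of mass greater than $2^j$ form a
path. The children of the piece hang off this path, unless the block is a single
vertex with two groups. The lower bound on slots follows from~\eqref{eq:live}. At
most $\ell\mu_C/2^j$ blocks ever have mass greater than $2^j$, and every block piece
other than the root comes from a child of such a block. There are at most $\mu_C/2^j$
groups.
\end{proof}

On the pieces of each order in each cluster we keep a multigraph of \emph{links},
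which is initially empty. A link is deleted when one of its ends is destroyed. Each
link stands for a walk in $G$ between the blocks of its ends, where the block of a
group means its vertex. These walks are used only in the analysis.

A piece $P'$ may have one distinguished link, its \emph{anchor}, whose other end we
call $a(P')$. Anchors prevent a piece from accumulating many links. Links are created
only by \textsc{AddLinks}. Its input is a set $A$ of pieces and a list of pairs
$(P,P')$, each with a \emph{base walk} from $P$ to $P'$. We require that $P\in A$ has
at most $4\ell$ links inside $A$ and that $P'\notin A$. The list must also be
\emph{independent}: the pieces $P$ are distinct, and the sets $\{P',a(P')\}$ are
disjoint.

The operation first deletes all links leaving $A$. Then it does the following for
each pair. If $P'$ still has an anchor, the anchor is replaced by a link from $a(P')$
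to $P$. The walk of this link consists of the walk of the old anchor, part of the
spine of $P'$, and the new base walk. In all cases, a link from $P$ to $P'$ along the
base walk becomes the new anchor of $P'$. Each pair thus increases the number of links
by one, and each base walk is part of at most three links over time.

\begin{lemma}\label{lem:links}
Every piece has at most $d$ links. Every set $X$ of pieces spans at most
$|X|\log_2|X|$ links. In particular, at least half of the pieces of $X$ have at most
$4\ell$ links inside $X$.
\end{lemma}

\begin{proof}
Apart from its own anchor, a piece gains links only as the first member of a pair,
after which it has at most $4\ell+2$. This gives the degree bound.

For the second claim we use the induction that bounds the density of subgraphs of
the hypercube~\cite{Har76}. Take the last call that created a surviving link inside
$X$. Its set $A$ splits $X$ into nonempty parts of sizes $k_1\le k_2$. All links
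between the parts were created by this call, which gave each piece at most two new
links. So there are at most $2k_1$ of them, and
$k_1\log_2k_1+k_2\log_2k_2+2k_1\le(k_1+k_2)\log_2(k_1+k_2)$.
\end{proof}

\subsection{Routing over Links}

The \emph{routing network below level $i$} has as nodes the vertices and the pieces
of levels $1,\dots,i-1$. Its arcs are the links, an arc between each piece and its
parent, and an arc between each vertex and each of its pieces of order $0$. Arcs may
be used in both directions.

A path in this network is \emph{traced} in $G$ as follows. We replace each link by its
walk. At each block piece, we move along its spine to where the next step begins.

\begin{definition}
A vector $r\in\mathbb R^V$ is \emph{$\theta$-small below level $i$} if
$|r(D)|\le\theta\tau_kw(D)$ for every cluster $D$ of every level $k<i$.
A \emph{trap} is a nonempty set $A$ of pieces of one order in one cluster, such that
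at most $3d\phi|A|$ links leave $A$ and at least $|A|/2$ pieces of that order and
cluster lie outside $A$.
\end{definition}

The \emph{activity} during a period is the sum of the weight added, the weights of the
clusters born, and the number of pieces and links created or destroyed.

\begin{lemma}\label{lem:route}
Fix $i$ and $\theta\le1$. There is a data structure with an operation \textsc{Route},
which may be called whenever a changing vector $r$ is $\theta$-small below level $i$.
It either returns a trap of level less than $i$, or \emph{succeeds}. On success it
holds
\begin{enumerate}
\item a vector $\rho$ on the slots, with entries at most $\theta\tau_{i-1}$ in absolute
value, and
\item a flow in the routing network with net outflows $r-\rho$ at the vertices and
zero at the pieces, which sends at most $\kappa K\theta\tau_k$ on each arc of
level $k$.
\end{enumerate}
If $r$ changes by a flow of congestion $\Delta$ on one edge $e$, the amortized cost is
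$\Ot(1+w_e\Delta/\theta)$. The remaining costs are $\Ot(1)$ per call and per unit of
activity, $\Ot(|A|)$ per trap $A$, and $\Ot(W)$ if $r$ is initially nonzero.
\end{lemma}

\begin{proof}
\emph{Spreading.} For each $k<i$ we keep a vector $\rho_k$ on the slots. Its entries
are at most $\theta\tau_k$ in absolute value, and they sum to $r(D)$ on each cluster
$D$ of level $k$. In each cluster all entries but one lie in
$\{0,\pm\theta\tau_k\}$. Changing their sum by $z$ therefore alters
$O(1+|z|/(\theta\tau_k))$ entries.

Between two calls, a cluster $D$ turns into a remainder $D'$ and some newborn
clusters. On the newborn clusters we recompute $\rho_k$. On $D'$, the sum needs a
correction of at most $2\theta\tau_kw(D\setminus D')$ plus the change in $r(D)$.
By~\eqref{eq:cutedge}, an update on $e$ contributes at most $\Lambda\tau_kw_e\Delta$
to that change. So the number of altered entries is within the stated bounds.

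We set $\rho=\rho_{i-1}$. It remains to route $\rho_{k-1}-\rho_k$ in each cluster of
each level $1\le k<i$. This vector sums to zero on the cluster. We measure it in units
of $2\theta\tau_{k-1}/M$, so its entries have absolute value at most $M$.

\emph{One order.} Every piece has an \emph{input}. At order $0$ this is the entry of
its slot, and at higher orders it is the sum of the loads of its children. Every link
carries an integer flow of absolute value at most $\kappa$. The \emph{load} $h_P$ is
the input of $P$ minus its net outflow on links. Call a link \emph{open} from $P$ to
$P'$ if its flow in that direction is less than $\kappa$. We maintain
\begin{equation}\label{eq:lip}
\lfloor h_P\rfloor\le\lfloor h_{P'}\rfloor+1\qquad\text{for every link open from $P$
to $P'$.}
\end{equation}

Suppose that the input of $P$ rises by at most $1$. If a link from $P$ to $P'$ now
violates~\eqref{eq:lip}, we send one unit along it and continue at $P'$. This
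restores $\lfloor h_P\rfloor$ and raises $\lfloor h_{P'}\rfloor$ by one. The old
floors decrease by one at each step. Loads are $\Ot(1)$, so the process stops after
$\Ot(1)$ steps. Then~\eqref{eq:lip} holds again: only the floor of the last piece has
changed, and each newly opened direction leads to a piece whose floor is at least as
large. Decreases are symmetric.

A change of exactly $\pm1$ in one input thus changes exactly one load, by $\pm1$. A
smaller change alters the loads by at most $2$ in $\ell_1$ norm, and alters all loads
other than $h_P$ by integers.

Deleting a link is handled as at most $2\kappa$ unit changes. A new link is at first
ignored by the process above. While it violates~\eqref{eq:lip}, we send one unit along
it and handle this as two unit changes. Each such move lowers the difference of the
two floors by at most $2$. So the reverse direction is never violated, and there are
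at most $\kappa$ moves.

\emph{All orders.} \textsc{Route} processes pending changes in increasing order, and
stops as soon as some order has a load of absolute value greater than $M$. Hence the
inputs that it processes have absolute value at most $(\ell+1)M$.

Suppose that the change of inputs at some order has $\ell_1$ norm $z$ and $\nu$
non-integer entries. It takes $\Ot(z+\nu)$ time. The resulting change at the next
order has norm at most $z+2\nu$ and at most $\nu$ non-integer entries. Each piece or
link that is created or destroyed adds $\Ot(1)$ to these quantities, and merging
postponed changes does not increase them. The growth over the orders is therefore
additive, which gives the time bound.

If all loads are at most $M$ in absolute value, each piece sends its load to its
parent. The single piece of order $\ell$ has load zero. Every arc carries at most
$\kappa$ units, which is at most $\kappa K\theta\tau_k$, and \textsc{Route} succeeds.

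\emph{Finding a trap.} Otherwise, take a piece of the failing order whose load has the
largest absolute value $H>M$ in its cluster. By symmetry assume that the load is
positive. Let $A_t$ be the set of pieces reachable from it along at most $t$ open
links. Let $A=A_t$ for the first $t$ with $|A_{t+1}|\le(1+\phi)|A_t|$. This set is
found in $\Ot(|A|)$ time, and $t\le\ell/\phi\le M/4$.

By~\eqref{eq:lip}, all loads in $A$ are at least $H-2t\ge H/2$. The loads sum to zero
and are all at least $-H$, so at least $|A|/2$ pieces lie outside $A$. At most
$d\phi|A|$ links are open out of $A$, and each of them brings in at most $\kappa$.
Every other link leaving $A$ carries $\kappa$ outward. The net outflow of $A$ is at
most $(\ell+1)M|A|\le\kappa\phi|A|$, so there are at most $(d+1)\phi|A|$ such links.
Hence $A$ is a trap.
\end{proof}

\section{Recursive Algorithm}
\label{sec:algo}

Our algorithm consists of two mutually recursive routines. \textsc{Balance} makes a
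residual demand small and tries to route it. \textsc{Repair} deals with the traps that
arise. All calls share the weights, clusters, pieces and links. Each call of
\textsc{Balance} has its own flow and its own copy of the data structure of
Lemma~\ref{lem:route}, both stored sparsely.

A call of \textsc{Balance} is given a level $i$, a tolerance $\theta$, a demand $b$,
and a \emph{response} $g_e$ for each edge. This is a nondecreasing
$(2/w_e)$-Lipschitz function, which may depend on the current weight $w_e$. The call
keeps potentials $y$, the flow $x_e=g_e((\nabla y)_e)$, and the residual $r=b-Bx$. The
residual is the gradient of the concave function
\[
\Psi(y)=\ip{y}{b}-\sum_e\int_0^{(\nabla y)_e}g_e(p)\,dp .
\]

The outermost calls have level $L+1$ and run on $G$. A call made by \textsc{Repair}
runs on $G_i[C]$ together with a source $s$ and a sink $t$. The edges at $s$ and $t$
have fixed weights, which satisfy~\eqref{eq:cutedge} at all levels up to $i$. In such
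a call, $\{s\}$ is treated in Step~2 as one more cluster, with threshold $\tau_i$ and
weight $N$. Pseudocode is given in Figure~\ref{fig:algo}.

\begin{figure}[ht]
\begin{algbox}
$\textsc{Balance}(i,\theta,b,g)$: set $y\leftarrow0$ and repeat the following.
\begin{enumerate}
\item If the stopping rule of the caller applies, return.
\item If a cluster $D$ of level $k<i$ has $|r(D)|>\theta\tau_kw(D)$, \emph{shift} it:
add $\operatorname{sign}(r(D))\cdot\theta/(10\Lambda^2\tau_k)$ to $y$ on $D$.
\item If there is no such cluster, call \textsc{Route}. If it succeeds, return. If it
finds a trap $A$, call $\textsc{Repair}(A)$.
\end{enumerate}

$\textsc{Repair}(A)$, for a trap of order $j$ in a cluster $C$ of level $i$:
\begin{enumerate}
\item Pick $\lceil|A|/2\rceil$ pieces of $A$ that each have at most $4\ell$ links
inside $A$, and pick $\lceil\beta2^j\rceil$ \emph{source slots} in each. Let $N$ be
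the number of source slots. The slots of $C$ that are now outside $A$ are the
\emph{sink slots}.
\item If $v\in C$ has $\sigma_v$ source slots and $\pi_v$ sink slots, add edges $(s,v)$
and $(v,t)$ to $G_i[C]$, with weights $\sigma_v,\pi_v$ and capacities
$\tau_i\sigma_v,\tau_i\pi_v$. Omit edges of weight zero.
\item Call \textsc{Balance} with level $i$, tolerance $\eta$, demand
$\frac12\tau_iN(\mathbf 1_s-\mathbf 1_t)$, responses $g_e(p)=\clip(p/w_e)$, and the
following stopping rule.
\begin{enumerate}
\item If $w(V)$ has grown by more than $N$, abandon the repair.
\item Otherwise, if $\Psi>9N/\beta$, split $C$ along a level set of $y$ and end the
repair.
\end{enumerate}
\item Convert the flow into an independent list of pairs, as described in the text.
\item If more than half of the pairs have had their first piece destroyed, return.
Otherwise call \textsc{AddLinks} on the other pairs and the surviving pieces of $A$.
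Then touch the \emph{used} vertices.
\end{enumerate}
\end{algbox}
\caption{The two recursive routines}
\label{fig:algo}
\end{figure}

\begin{lemma}\label{lem:shift}
Shifting $D$ increases $\Psi$ by at least $\theta^2w(D)/(20\Lambda^2)$. It takes
$\Ot(w(D))$ time, including the work that it causes in \textsc{Route}.
\end{lemma}

\begin{proof}
Let $\lambda=\theta/(10\Lambda^2\tau_k)$. The edges leaving $D$ have total weight at
most $5w(D)$. By the Lipschitz bound and~\eqref{eq:cutedge}, the gain is at least
\[
\lambda|r(D)|-\sum_{e\text{ leaving }D}\frac{\lambda^2u_e^2}{w_e}
\;\ge\;\lambda\theta\tau_kw(D)-5\lambda^2\Lambda^2\tau_k^2w(D)
\;=\;\frac{\theta^2w(D)}{20\Lambda^2}.
\]
Each $x_e$ changes by at most $2\lambda u_e/w_e\le\theta$, which costs $\Ot(w_e)$ in
Lemma~\ref{lem:route}. It affects the sums of $r$ over $O(\ell)$ clusters. We store
these sums and keep a list of the clusters that violate the test in Step~2.
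\end{proof}

Step~1 of \textsc{Repair} is possible by Lemmas~\ref{lem:pieces} and~\ref{lem:links}.
Since $A$ is a trap, there are at least $N$ sink slots. Initially $C$ has at most
$2^j|A|\le2N/\beta$ other slots. Slots created during the repair are not sink slots.
So unless the repair is abandoned,
\begin{equation}\label{eq:nonsink}
\text{at most $3N/\beta$ slots of $C$ are not sink slots.}
\end{equation}

We now describe Step~4, which is reached when \textsc{Route} has succeeded. Add the
flow held by \textsc{Route} to the flow $x$. The net outflow of $s$ is at least
$(\frac12-\eta)\tau_iN\ge\frac38\tau_iN$. The only imbalance at nodes other than $s,t$
is $\rho$, which is at most $\eta K\tau_i\le\beta\tau_i/24$ per slot. We move the part
of $\rho$ on sink slots to the edges $(v,t)$, which then carry at most
$2\tau_i\pi_v$. By~\eqref{eq:nonsink}, the remaining imbalance is at most
$\tau_iN/8$.

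Lemma~\ref{lem:round} now gives an acyclic $s$--$t$ flow of at least $N/4$
\emph{units} of size $\tau_i$. We label them with distinct source slots. An edge $e$
of $G_i$ carries at most $u_e+\tau_i\le2u_e$. An arc of level $k<i$ carries at most
$\tau_k/K$, because $\kappa K\eta\le1/K$ and $\tau_k/K$ is a multiple of $\tau_i$.

Next we stop each unit as early as possible. Give each sink slot two \emph{seats}. A
vertex is \emph{full} if it has no free seat, and a piece is full if all its vertices
are. Process the nodes in topological order. The units that reach a node take free
seats at its vertices, until no unit remains or the node is full. The remaining units
move on along outgoing arcs and edges, within the amounts given by the integral flow.
Units that reach $t$ are lost. The base walk of a seated unit is its path traced in
$G$ and continued along the last spine to its seat.

Each seated unit gives a pair $(P,P')$. Here $P\in A$ is the piece in which its source
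slot was picked, and $P'$ is the current piece of order $j$ in $C$ that contains its
seat. We greedily select a maximal independent list of these pairs. The \emph{used}
vertices are the full vertices, together with the vertices of each block piece that is
reached by a unit or is the second member of a selected pair.

\begin{lemma}\label{lem:repair}
In Step~3(b) we can find a valid argument $X$ for \textsc{Split} with $w(X)\ge N/2$.
Step~4 selects $p$ pairs, where
\[
p\ge\frac{N}{72d\,2^j}\ge12d\phi|A|,
\]
and the used vertices have total weight $O(\ell^3N/\beta^2)$. Apart from nested
repairs, the call takes $\Ot(N)$ time plus $\Ot(1)$ per unit of activity.
\end{lemma}

\begin{proof}
\emph{The cut.} Sort the vertices of positive potential in decreasing order of $y$.
Let $S$ be the longest prefix with fewer than $N$ sink slots. By~\eqref{eq:nonsink},
$w(S)\le4N/\beta$. Let $E^*$ consist of the edges at $s$, the edges meeting $S$, and
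the sink edge of the next vertex, if there is one. In the estimate below we scale the
weight and capacity of this last edge down together, so that its weight is at most
$N$. This can only increase $\Psi$. The total weight of $E^*$ is then at most
$2N+4w(S)\le18N/\beta$.

Consider the level sets $\{y\ge\vartheta\}$ for $0<\vartheta\le y_s$. Those not
contained in $S\cup\{s\}$ are left by sink edges of $E^*$ with total capacity at least
$\tau_iN$. Suppose that all the others have capacity at least $\tau_iN/2$. Then
$\sum_{e\in E^*}|(\nabla y)_e|\ge\frac12\tau_iNy_s$. Since
$\int_0^z\clip(z'/w)\,dz'\ge\max\{0,|z|-w/2\}$, we get $\Psi\le9N/\beta$.

So in Step~3(b) there is a level set $X\cup\{s\}$ with $X\subseteq S$ and capacity less
than $\tau_iN/2$. Then $X$ has more than $N/2$ source slots, and $C\setminus X$ has
more than $N/2$ sink slots. The edges of $G_i$ between them have capacity less than
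$\tau_iN/2$. The lighter side is therefore a valid argument for \textsc{Split}, and it
can be listed in $O(w(S))$ time.

\emph{The pairs.} A unit is lost from $v$ only if $v$ is full. In that case $2\pi_v$
units are seated at $v$ and at most $2\pi_v$ are lost from it. So at least $N/8$ units
are seated. A selected pair conflicts with the at most $2^j$ units that have the same
first piece, and with the units seated in at most $2d+2$ pieces. A piece has at most
$2^{j+1}$ seats, so this is at most $9d\,2^j$ units in all. This gives the first bound
on $p$. The second follows from $N\ge\beta2^j|A|/2$ and the choice of $\phi$.

\emph{The used vertices.} At most $N$ seats are taken, so the full vertices have total
weight at most $4N/\beta$. The same bound holds for the slots of the full pieces of
any one level and order. A unit leaves a node other than $s$ only if the node is full.
Hence a piece that is reached is full, or is the parent of a full piece, or is linked
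to one. By Lemma~\ref{lem:pieces}, the parent and the linked neighbors of a piece have
together at most $(d+2)/\beta$ times as many slots as the piece itself. Summing over
levels and orders gives $O(\ell^3N/\beta^2)$. The second members of the pairs add at
most $2^j\lceil|A|/2\rceil\le N/\beta$.

\emph{The time.} The graph of Step~2 is represented implicitly. Doubling a weight does
not decrease $\Psi$. So by Lemma~\ref{lem:shift}, all shifts before the last have
total weight $\Ot(N)$. Every edge that carries flow meets a shifted set, so these
edges also have total weight $\Ot(N)$. By~\eqref{eq:cutedge}, the last shifted cluster
has $|r(D)|=\Ot(N)\tau_k$, and hence $w(D)=\Ot(N)$.

The cost of finding a trap is charged to the nested repair that it causes. The support
of the flow in Step~4 is bounded by the work done so far. We keep sets of units in
balanced trees, so that splitting and merging them costs $O(\ell)$ per arc. Searching
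for seats costs $\Ot(1)$ per node, per unit, and per vertex of a block piece that is
reached.
\end{proof}

The cluster $V$ of level $L$ is never split, since this would require a cut of $G$ with
capacity less than $\tau_LN/2<1$.

\begin{lemma}\label{lem:total}
Suppose that the outermost caller adds at most $n/2$ to the total weight. Then
$w(V)\le W$ at all times. The total activity and the total time of all repairs are
$\Ot(W)$.
\end{lemma}

\begin{proof}
We first bound the sum of $N$ over completed repairs, as long as $w(V)\le W$. Nested
repairs have strictly decreasing levels, so repairs of the same level are disjoint in
time. Abandoned repairs therefore contribute $O(\ell W)$. Those that end in a split
contribute $O(\ell^2W)$ by Lemma~\ref{lem:clusters}.

For the others, fix a cluster $C$ and an order $j$ at which a trap occurs. Then
$\mu_C>2^j$, so at most $n_j=4\ell\mu_C/2^j$ pieces of this order ever exist. If a
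repair selects $p$ pairs and adds no links, then $p/2$ of these pieces were destroyed
while it ran. If it adds links, their number rises by at least
$p/2-3d\phi|A|\ge p/4$. Here we use that nested repairs add no links at this level.

Outside \textsc{AddLinks}, links disappear only with pieces. The links lost in this way
and the links that remain number at most $dn_j$ together. So the sum of $p$ is
$O(dn_j)$, and by Lemma~\ref{lem:repair} the sum of $N$ is $O(\ell^3\mu_C)$. Summing
over orders and clusters gives
\begin{equation}\label{eq:sumN}
\sum_{\text{repairs}}N=O(\ell^7W).
\end{equation}

This bound does not depend on $\gamma$, $K$ or $\eta$. The total weight touched is
therefore $O(\ell^{10}W/\beta^2)$, and touches add at most $n/4$ by the choice of
$\gamma$. Now suppose that some doubling is the first to take $w(V)$ above $W$. The
split, refill or call of \textsc{AddLinks} that requested it took place while
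$w(V)\le W$, and is covered by our estimates. With Lemma~\ref{lem:clusters}, the total
weight after this doubling is at most $n+n/2+n/4+n/4=W$, a contradiction.

Lemmas~\ref{lem:clusters} and~\ref{lem:pieces} and equation~\eqref{eq:sumN} now bound
the activity by $\Ot(W)$. Storing the mass and live weight of each block lets us
maintain clusters and pieces in $\Ot(1)$ time per unit of activity. Each unit is also
processed by at most $L+1$ active calls of \textsc{Balance}. Since $N\ge1$,
equation~\eqref{eq:sumN} bounds the number of completed repairs, so every repair
terminates by induction on its level. The time bound follows from
Lemma~\ref{lem:repair}.
\end{proof}

It remains to show that a flow on links can be realized in $G$.

\begin{lemma}\label{lem:embed}
There is $\alpha=\Ot(1)$ such that $\opt(r)\le\alpha\theta$ whenever \textsc{Route}
succeeds on a demand $r$ in a call of level $L+1$ and tolerance $\theta$.
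\end{lemma}

\begin{proof}
We show by induction on $i$ that sending $\tau_i$ along the walk of every link ever
created at level $i$ causes congestion at most $\Gamma=O(\ell^2Q^2)$. Opposite
traversals of an edge are added, not cancelled. Only repairs that call
\textsc{AddLinks} matter, and these touch their used vertices. The walks have three
kinds of parts.

\emph{Edges used directly.} A unit leaves a vertex only if the vertex is full, and it
is then touched. So an edge $e$ is used directly in at most $2Q$ repairs, each sending
at most $2u_e$.

\emph{Spines.} A repair uses the spine of a block piece of level $k$ only if it
touches all vertices of the piece. If $k<i$, it sends at most
$(d+\ell+2)\tau_k/K\le\tau_k$ along the spine. If $k=i$, the piece is the second
member of a pair, and it sends $\tau_k$. Every edge of the spine has capacity at least
$\tau_k$.

Fix a cluster, an order, and a position on the tour. The blocks of the pieces whose
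spines contain this position form a decreasing sequence over time. A vertex that is
live at the last use is touched at every use, so there are at most $Q$ uses. An edge
lies on the tours of at most $Q+1$ clusters of each level, because every birth after
the start touches its endpoints. Summing over levels and orders, spines contribute
congestion $O(\ell^2Q^2)$.

\emph{Lower links.} A link of level $k<i$ is used only if one of its ends is full. Each
end has a vertex that belongs to it for as long as it exists. So the link is used in
at most $2Q$ repairs, each sending at most $\tau_k/K$. By induction these links
contribute congestion at most $2Q\ell\Gamma/K$.

Each base walk lies in at most three links. The congestion at level $i$ is therefore at
most $O(\ell^2Q^2)+6Q\ell\Gamma/K$. Since $K\ge12\ell Q$, this is at most $\Gamma$ when
the constant in $\Gamma$ is large enough.

Finally, consider a success at level $L+1$. The only cluster of level $L$ is $V$, and
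$r(V)=0$ throughout the call, so $\rho$ stays zero. Decompose the flow held by
\textsc{Route} into paths and trace them in $G$. Links contribute congestion at most
$\kappa K\theta\ell\Gamma$. A piece of level $k$ passes $O(\ell\kappa K\theta\tau_k)$,
and an edge lies on the spines of $O(\ell^2Q)$ current pieces. The total congestion is
$\Ot(\theta)$.
\end{proof}

\section{Approximate Maximum Flows}
\label{sec:flow}

By Lemma~\ref{lem:shift}, the time needed per unit of progress is proportional to
$\theta^{-2}$. To get a linear dependence on $1/\epsilon$, we use a tolerance of about
$\sqrt\epsilon$ and average about $1/\epsilon$ rounds. Each round passes its residual
on to the next.

To \emph{boost} an edge $e$ means to double the weights of those endpoints that have
weight $w_e$. This doubles $w_e$ and adds at most $2w_e$ to the total weight.
Figure~\ref{fig:outer} gives the routine, in which $\Theta$ and $c'$ are large absolute
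constants.

\begin{figure}[ht]
\begin{algbox}
$\textsc{AlmostRoute}(G,b,\epsilon)$
\begin{enumerate}
\item Initialize the weights and clusters. Set $T\leftarrow\lceil3\Theta\ell/\epsilon\rceil$,
$\theta\leftarrow1/(\alpha\lceil\sqrt T\rceil)$, and $x^0,y^0,R^0\leftarrow0$.
\item For $t=1,\dots,T$:
\begin{enumerate}
\item Call \textsc{Balance} with level $L+1$, tolerance $\theta$, demand $b+R^{t-1}$,
and
\[
g_e(p)=\clip\Big(x^{t-1}_e+\frac{(\nabla y^{t-1})_e+p}{w_e}\Big)+\frac{p}{w_e}.
\]
Denote its potentials by $\delta$. After each shift, boost edges while
$|(\nabla\delta)_e|>\Theta w_e$.
\item Let $\delta^t$, $f^t$, $R^t$ and $w^t$ be its final potentials, normalized flow,
residual and weights. Set $y^t\leftarrow y^{t-1}+\delta^t$ and
$x^t\leftarrow\clip(x^{t-1}+\nabla y^t/w^t)$.
\item Boost edges while $|(\nabla y^t)_e|>\Theta w_e$.
\end{enumerate}
\item Return $\bar x=\frac1T\sum_tf^t$.
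\end{enumerate}
\emph{Stopping rule.} Stop if the clusters shifted in the outermost calls have total
weight greater than $c'\Lambda^2W/\theta^2$, or if a boost would take the weight added
by boosts above $n/2$. Let $Y$ be the sum of the vectors $y^t$ computed so far. Return
the level set of $Y$ or of the current $\delta$ that has the largest ratio.
\end{algbox}
\caption{The outer loop}
\label{fig:outer}
\end{figure}

\begin{lemma}\label{lem:almost}
For $0<\epsilon\le1$, \textsc{AlmostRoute} takes $\Ot(n/\epsilon)$ time. It returns
either a cut of ratio greater than $1$, or a flow $\bar x$ with
$\norm{\bar x}_\infty\le1+\epsilon$ and $\opt(b-B\bar x)\le\epsilon$.
\end{lemma}

\begin{proof}
The stopping rule ensures that Lemma~\ref{lem:total} applies, so repairs cost $\Ot(W)$.
The outermost shifts cost $\Ot(W/\theta^2)=\Ot(WT)$, and starting a round costs
$\Ot(W)$. Doubling $w_e$ changes the normalized flow on $e$ by $O(1)$, so weight changes
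cost $\Ot(W/\theta)$ in total. This gives the time bound.

By construction and by Lemma~\ref{lem:embed},
\begin{equation}\label{eq:round}
f^t=x^t+\nabla\delta^t/w^t,\qquad Bf^t=b+R^{t-1}-R^t,\qquad\opt(R^t)\le T^{-1/2}.
\end{equation}

\emph{Suppose that all rounds finish.} Then $b-B\bar x=R^T/T$, which can be routed with
congestion at most $\epsilon$. Fix an edge $e$. Boosting ensures that
$|(\nabla y^{t-1})_e|\le\Theta w^t_e$ and $|(\nabla y^t)_e|\le2\Theta w^t_e$. Over a run
of rounds with the same value of $w^t_e$, the terms $(\nabla\delta^t)_e/w^t_e$ therefore
telescope to at most $3\Theta$ in absolute value. There are at most $\ell$ such runs, so
$|\bar x_e|\le1+3\Theta\ell/T\le1+\epsilon$.

\emph{Suppose that the stopping rule applies,} and that no level set of $Y$ or $\delta$
has ratio greater than $1$. We derive a contradiction. If the rule was triggered by a
boost, imagine that this one boost has been made. In either case $\sum_ew_e\le3W$. The
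constants in $O(\cdot)$ below do not depend on $\Theta$ or $c'$.

Let $x^*=\operatorname{sign}(\nabla Y)$, so that $\ip{Y}{b-Bx^*}\le0$. Define
\[
\Phi(x,y)=\frac12\sum_e\Big(w_e(x_e-x^*_e)^2+\frac{(\nabla y)_e^2}{w_e}\Big),
\qquad E_t=\sum_e\frac{(\nabla\delta^t)_e^2}{w^t_e}.
\]
Since $x^t$ is a projection onto a box that contains $x^*$,
\[
\sum_ew^t_e(x^t_e-x^{t-1}_e)(x^t_e-x^*_e)\le\ip{\nabla y^t}{x^t-x^*}
=\ip{y^t}{Bf^t-Bx^*}-\sum_e\frac{(\nabla y^t)_e(\nabla\delta^t)_e}{w^t_e}.
\]
Apply the identity $2z(z-z')=z^2-z'^2+(z-z')^2$ to both sums and use~\eqref{eq:round}.
With $\Phi$ evaluated at the weights $w^t$, we get
\begin{equation}\label{eq:prox}
\Phi(x^t,y^t)-\Phi(x^{t-1},y^{t-1})+\tfrac12E_t
\le\ip{y^t}{b-Bx^*}+\ip{y^t}{R^{t-1}-R^t}.
\end{equation}

We sum this over the rounds $1,\dots,k$ that have completed Step~2(b). The first terms on
the right sum to at most zero. The second terms sum to
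$\sum_{t\le k}\ip{\delta^t}{R^{t-1}}-\ip{y^k}{R^k}$. By~\eqref{eq:dual},
\eqref{eq:round} and the Cauchy--Schwarz inequality, for $R\in\{R^{t-1},R^t\}$ we have
\begin{equation}\label{eq:err}
\ip{\delta^t}{R}\le\sqrt{3WE_t/T}\le\tfrac14E_t+3W/T .
\end{equation}
Also $|\ip{y^k}{R^k}|\le\norm{\nabla y^k}_1\le\Phi(x^k,y^k)+O(W)$, where we use the final
weights.

The initial value of $\Phi$ is $O(W)$. All weight changes together raise its first part by
$O(W)$, and they never raise its second part. A boost in Step~2(c) lowers the second part
by at least $\Theta^2w_e/4$. Altogether,
\begin{equation}\label{eq:energy}
\sum_{t\le k}E_t+\Theta^2\sum_{\text{boosts in 2(c)}}w_e=O(W).
\end{equation}

Next consider $\Psi$, which is zero at the start of each round. At the end of round $t$
its gradient is $R^t$. The Lipschitz bound on the responses then gives
$\Psi(\delta^t)\le\ip{\delta^t}{R^t}+E_t$. By~\eqref{eq:err} and~\eqref{eq:energy}, these
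final values sum to at most $O(W)$. In an unfinished round we have
$\ip{\delta}{b}\le\norm{\nabla\delta}_1$ by assumption, and so
\[
\Psi(\delta)\le\sum_e\Big(3|(\nabla\delta)_e|-\frac{(\nabla\delta)_e^2}{2w_e}\Big)\le O(W).
\]

For $|x|\le1$, the functions $\clip(x+z/w)$ and $\clip(x+z/(2w))$ of $z$ differ by at most
$2$, and they agree when $|z|\ge4w$. Hence doubling $w_e$, for any reason, changes $\Psi$
by at least $(\nabla\delta)_e^2/(4w_e)-16w_e$. The negative terms sum to $O(W)$ over the
whole run. Combining this with Lemma~\ref{lem:shift} gives
\[
\frac{\theta^2}{\Lambda^2}\sum_{\text{outermost shifts}}w(D)
+\Theta^2\sum_{\text{boosts in 2(a)}}w_e=O(W).
\]
For large enough $\Theta$ and $c'$, this bound and~\eqref{eq:energy} show that the stopping
rule does not apply. This is the desired contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes a connected undirected graph with $m$ edges
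and integer capacities in $[1,U]$, a demand $b$, and $\epsilon\in(0,1]$, and returns a
$(1+\epsilon)$-approximate flow/cut solution in $O(m\epsilon^{-1}\polylog(mU))$ time.
\end{theorem}

\begin{proof}
Apply the degree reduction, and assume $b\ne0$. We keep a cut of ratio $\lambda$. By
Lemma~\ref{lem:tree} we can start with $\lambda\ge\opt(b)/m$. Starting from $\epsilon'=1$,
we repeatedly call \textsc{AlmostRoute} on $b/((1+\epsilon')\lambda)$ with error
$\epsilon'$. If it returns a cut, $\lambda$ grows by a factor of at least $1+\epsilon'$. If
it returns a flow, then
\[
\opt(b)\le(1+2\epsilon')(1+\epsilon')\lambda\le(1+5\epsilon')\lambda .
\]
In that case we stop if $\epsilon'\le\epsilon/11$, and halve $\epsilon'$ otherwise. There
are $O(\log m)$ calls with $\epsilon'=1$ and $O(1)$ calls for each later value. They take
$\Ot(m/\epsilon)$ time in total.

We now have a flow of congestion at most $(1+\epsilon')^2\lambda$. Its residual $r$
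satisfies $\opt(r)\le\omega$, where $\omega=\epsilon'(1+\epsilon')\lambda$. A call on
$r/\omega$ with error $1/2$ cannot return a cut. It therefore gives a flow of congestion at
most $3\omega/2$ and halves the bound on the residual. As in~\cite{She13}, we repeat this
$\lceil\log_2m\rceil$ times and route what remains by Lemma~\ref{lem:tree}. These
corrections add congestion at most $4\omega$. The resulting flow meets $b$ exactly and has
congestion at most $(1+11\epsilon')\lambda\le(1+\epsilon)\lambda$.
\end{proof}

For a single source and sink, the dependence on $U$ can be removed in the usual way.

\begin{corollary}\label{cor:st}
In an undirected graph with arbitrary positive capacities, an $s$--$t$ flow and an
$s$--$t$ cut whose values are within a factor of $1+\epsilon$ can be computed
deterministically in $O(m\epsilon^{-1}\polylog(n))$ time.
\end{corollary}

\begin{proof}
Merge parallel edges. If $\epsilon<1/n$, use the exact $O(mn\log n)$ time algorithm
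of~\cite{ST83}. Otherwise let $u^*$ be the smallest capacity on the $s$--$t$ path of a
maximum capacity spanning tree. The maximum flow value lies in $[u^*,mu^*]$.

Truncate the capacities at $4mu^*$ and round them down to multiples of $\epsilon u^*/(4m)$.
Apply Theorem~\ref{thm:main} with error $\epsilon/4$ to the component of $s$ and $t$. Here
$U=O(m^2/\epsilon)$, which is polynomial in $n$. The cut that is returned is too small to
contain a truncated edge, and rounding changed its capacity by at most $\epsilon u^*/4$.
Scaling the returned flow to congestion $1$ gives the claim.
\end{proof}

\end{document}
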